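# A short proof of the Arnold conjecture over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bai and Xu bounded the number of 1-periodic orbits of a nondegenerate Hamiltonian on any closed symplectic manifold from below, in terms of its integral homology and with the torsion at all primes counted together. We prove their theorem using one compact moduli space of spheres and one finite-dimensional perturbation. Counting spheres gives a matrix over $\mathbb Z[T^{\pm1}]$. If there were too few orbits, exchanging the tails of two spheres near the same orbit would cancel terms of a minor which topology forces to survive. No Floer complex is constructed.

## 1. Introduction

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n>0$, and let $H:S^1\times M\to\mathbb R$ be smooth, with $S^1=\mathbb R/\mathbb Z$. Assume that $H$ is nondegenerate: no 1-periodic orbit of its Hamiltonian flow has $1$ as a Floquet multiplier. Write $\mathcal P$ for the finite set of contractible 1-periodic orbits.

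Let $N\ge0$ generate the subgroup $c_1(\pi_2M)\subset\mathbb Z$. For $i\in\mathbb Z/2N$, let $\tau_i$ be the number of invariant factors of the torsion subgroup of $\bigoplus_{j\equiv i}H_j(M;\mathbb Z)$.

**Theorem A** (Bai–Xu [BX22b]).
$$\#\mathcal P\ \ge\ \operatorname{rank}H_*(M;\mathbb Q)+2\sum_{i\in\mathbb Z/2N}\tau_i .$$

Bounds of this kind, conjectured by Arnold, were proved for tori by Conley–Zehnder, for monotone manifolds by Floer, and for semipositive manifolds by Hofer–Salamon and Ono. For general $M$, the rational bound is due to Fukaya–Ono, Liu–Tian and Ruan; see [BX22b] for references. Abouzaid–Blumberg [AB21] treated finite fields. Integral Floer theory was constructed in [BX22b], independently by Rezchikov [Rez22], and further in [BX26]. The preprint [OAI26] gives an example in which the bound of Theorem A is attained and is smaller than the stable Morse number.

### 1.1. Proof strategy

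Let $CM$ be a Morse complex of $M$ over $\mathbb Z$, graded modulo $2N$. Theorem A follows by elementary algebra from the next statement.

**Theorem B.** *Suppose that $[\omega]$ is integral and $r>\#\mathcal P$. There are degree-preserving chain maps $\Phi_a:CM\to CM$, $a\in\mathbb Z$, almost all zero, such that:*

1. *on homology, $\Phi_a$ is zero for $a<0$ and invertible for $a=0$;*
2. *every $r\times r$ minor of $\Phi=\sum_a\Phi_aT^a$ lies in $T\mathbb Z[T]$.*

The map $\Phi_a$ counts spheres of area $a$ which satisfy Floer's equation on a long but finite cylinder. A minor therefore counts $r$-tuples of spheres. Energy is bounded, so at some place on the cylinder all $r$ spheres are close to periodic orbits, and two are close to the same orbit. We modify the equation so that their tails can be exchanged exactly. This gives a sign-reversing involution.

### 1.2. Relation to earlier work

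The earlier proofs build compatible charts for all moduli spaces of broken Floer trajectories. They smooth these charts by equivariant smoothing theory and perturb them inductively, using a transversality theory based on Whitney stratifications. The present proof needs none of these steps and no coherent orientations. It gives the inequality only, and does not construct Floer homology.

Several ideas are borrowed.

- The spheres are those of Piunikhin–Salamon–Schwarz [PSS96]. That the Floer differential is dispensable over $\mathbb Q$ is used by Filippenko–Wehrheim [FW22].
- The involution is that of Lindström [Lin73] and Gessel–Viennot [GV85].
- Integer counts come from the polynomial perturbations of Fukaya–Ono [FO01] and Parker [Par13], developed in [BX22a] and [AB24]. For the case we need, a dimension count on a Nash blow-up suffices.
- Parametrizing domains by maps to projective space follows Siebert and Abouzaid–McLean–Smith [AMS21]. Splitting rational maps by their poles is the factorization property familiar from monopole and zastava spaces.
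- Replacing a thickened moduli space by a neighbourhood in a vector bundle is the device underlying Milnor's and Lashof's stable smoothing. The deformation to complex-linear operators and the gluing norms are standard [MS12].

### 1.3. Outline

Section 2 proves the perturbation result. Section 3 introduces the modified Floer equation. Section 4 states the existence of a global chart and deduces Theorems B and A. Section 5 constructs the chart.

## 2. FOP sections in virtual dimension at most one

Let $X$ be a complex orbifold, $W\to X$ a holomorphic orbifold vector bundle, and $P$ a manifold with corners. We work over an open subset of $P\times X$. A point is *free* if its isotropy group is trivial.

**Definition 2.1.** A section of $W$ is *FOP* (Fukaya–Ono–Parker) if it is locally a finite sum $\sum c_i\sigma_i$, with $c_i$ smooth complex functions on $P\times X$ and $\sigma_i$ holomorphic sections over $X$. In a chart, the $c_i$ are invariant and the $\sigma_i$ equivariant. A finite family of FOP sections *generates* $W$ if every germ of a holomorphic section is a combination of its members with smooth coefficients.

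**Lemma 2.2.**

1. *A continuous section over a compact set is a uniform limit of FOP sections.*
2. *Products, inverses and spectral projections of FOP endomorphisms are FOP.*
3. *Over a small chart $(D,\Gamma)$, finitely many holomorphic sections generate $W$. They also generate its pullback to the product with any other chart $(D',\Gamma')$.*

*Proof.* (1) The value at a point is fixed by the isotropy group. By averaging, it is the value of a local holomorphic section. Now use a partition of unity.

(2) Products are clear. For inverses use Cayley–Hamilton, and for spectral projections integrate the resolvent.

(3) Linearize the action and trivialize $W$ equivariantly. Let $F(x,x')$ be holomorphic near an orbit. Divide $F(\xi,x')$ successively by the monic polynomials $\prod_{g\in\Gamma}(\xi_i-(gx)_i)$, and put $\xi=x$. This writes $F$ as a combination of the monomials $x^\alpha$, $\alpha_i<|\Gamma|$, with $\Gamma$-invariant holomorphic coefficients. Apply this to the components of a section and average over $\Gamma\times\Gamma'$. It follows that the $\Gamma$-averages of the $x^\alpha w$ generate, where $w$ runs through a basis of the fibre. ∎

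Let $e$ be an FOP idempotent of $W$, and let $F$ be a real vector bundle on $P$. Let $\mathcal S$ be a section of $\mathcal E=\operatorname{im}e\oplus F$ whose first component is FOP and whose second is smooth. Its *virtual dimension* is $\dim_{\mathbb R}(P\times X)-\operatorname{rank}_{\mathbb R}\mathcal E$. Suppose that $(\sigma_i)$ generates $W$ and that finitely many sections $(\sigma'_j)$ span $F$. Put
$$\mathcal S_{\alpha,\alpha'}=\mathcal S+\Big(\sum\alpha_i\,e\sigma_i,\ \sum\alpha'_j\sigma'_j\Big),\qquad \alpha_i\in\mathbb C,\ \alpha'_j\in\mathbb R .$$

**Proposition 2.3.** *For almost every $(\alpha,\alpha')$, the section $\mathcal S_{\alpha,\alpha'}$ is transverse to zero at free points, over every stratum of $P$. Moreover, where the virtual dimension is at most one, its free zeros form a closed set.*

*Proof.* The first claim is Sard's theorem. For the second it suffices to work in one small chart $(D,\Gamma)$ of complex dimension $d$, with trivialized bundles.

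Let $e_0$ be the value of $e$ at the centre. The FOP automorphism $e_0e+(1-e_0)(1-e)$ carries $\operatorname{im}e$ onto $E_0=\operatorname{im}e_0$. So we may assume that $W=E_0$ and $e=1$.

Let $Q:D\to\operatorname{Hom}(\mathbb C^l,E_0)$ have as columns all the holomorphic sections occurring in $\mathcal S$ and the $\sigma_i$. The first component of $\mathcal S_{\alpha,\alpha'}$ is then $Q(c+A\alpha)$, with $c$ and $A$ smooth. Since the $\sigma_i$ generate, $Q$ is onto at free points, and $Q(AA'-1)=0$ for some smooth matrix $A'$.

Let $\widehat D$ be the closure of $\{(x,\ker Q(x)):x\text{ free}\}$ in the product of $D$ with a Grassmannian. It is a union of irreducible components of the analytic set $\{(x,K):K\subset\ker Q(x)\}$, and it has pure dimension $d$. Its part $\partial\widehat D$ over the nonfree points is a nowhere dense analytic subset. Hence $\partial\widehat D$ is a countable union of manifolds of real dimension at most $2d-2$. By continuity, $AA'-1$ takes values in $K$ at every $(x,K)\in\widehat D$. Thus $A$ maps onto $\mathbb C^l/K$.

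Suppose that a nonfree point $(p,x)$ is a limit of free zeros. Then the $F$-component vanishes there, and $c+A\alpha\in K$ for some $(x,K)\in\partial\widehat D$. These are $\operatorname{rank}_{\mathbb R}\mathcal E$ equations on $P\times\partial\widehat D$, and they are submersive in $(\alpha,\alpha')$. Since $\operatorname{rank}_{\mathbb R}\mathcal E>\dim P+2d-2$, they have no solution for almost every $(\alpha,\alpha')$. ∎

## 3. Floer's equation with cuts

Except in §4.5, we assume that $[\omega]$ is integral, and we fix $r>\#\mathcal P$.

### 3.1. The linear model

For each $\gamma\in\mathcal P$ choose a loop of Darboux charts $\varphi_{\gamma,t}:B_\delta\to M$ centred at $\gamma(t)$. Take the charts of different orbits to be disjoint for each $t$. Twisting by a unitary loop changes the Conley–Zehnder index by an arbitrary even integer, so we can arrange $|\mu_{CZ}(\gamma)|\le1$.

In the moving chart, the flow is generated by a Hamiltonian with a critical point at $0$. Cut off its cubic remainder near $0$. This is a $C^2$-small change of $H$ and does not change $\#\mathcal P$. Shrink $\delta$, and choose compatible almost complex structures $J_t$ which are standard in the charts. Floer's equation in the chart of $\gamma$ is now
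$$\mathcal L\xi:=\partial_s\xi+i\partial_t\xi+S(t)\xi=0 .$$
By nondegeneracy, $\mathcal L:W^{1,4}(\mathbb R\times S^1)\to L^4$ is invertible [Sal99].

Identify the cylinder with $\mathbb P^1\setminus\{0,\infty\}$ by $z=e^{2\pi(s+it)}$. Call $[-1,1]\times S^1$ the *core*. Let $\beta(s)\in[0,1]$ equal $1$ for $s\le-\frac12$ and $0$ for $s\ge\frac12$.

For continuous $\xi$, let $\xi^-$ be the holomorphic function on $\{s>-1\}\cup\{\infty\}$ given by the Fourier modes of index $\le0$ of $\xi|_{s=-1}$. Define $\xi^+$ on $\{s<1\}\cup\{0\}$ from the modes of index $\ge0$ of $\xi|_{s=1}$. On the core put
$$G\xi=(\partial_s+i\partial_t)\xi-\beta'(\xi^--\xi^+).$$
This operator is complex linear and $\int G\xi=0$. Moreover,
$$G\xi\in\beta'\mathbb C^n\iff G\xi=0\iff \xi=\beta\xi^-+(1-\beta)\xi^+\ \text{ on the core}.\tag{3.1}$$
Indeed, if $G\xi=0$, then $\xi-\beta\xi^--(1-\beta)\xi^+$ is holomorphic, and each of its Fourier modes vanishes on one of the two boundary circles. We also have
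$$\operatorname{im}G+\beta'\mathbb C^n=L^4(\text{core}),\tag{3.2}$$
because $\xi^\pm$ are constant when $\xi$ is the Cauchy transform of a form supported in the core.

Call a function on the left or right half-cylinder *admissible* if it extends holomorphically over the complementary disc of $\mathbb P^1$. By (3.1), a function with $G\xi=0$ is the same as an arbitrary pair of admissible functions, one on each side.

**Lemma 3.1.** *There are $\ell>2$, a real splitting $\mathbb C^n=Y^-\oplus Y^+$, and a continuous path of bounded real-linear operators $C_\sigma:C^0\to L^4$ on $[-\ell+1,\ell-1]\times S^1$, $0\le\sigma\le1$, with the following properties.*

1. *$C_0=0$, and every $\mathcal L-C_\sigma$ is invertible.*
2. *On either side of the core, $(\mathcal L-C_1)\xi$ depends only on the restriction of $\xi$ to that side.*
3. *On the core, $(\mathcal L-C_1)\xi=G\xi+\beta'(\kappa^-\xi+\kappa^+\xi)$. Here $\kappa^-\xi\in Y^-$ depends only on the left side, and $\kappa^+\xi\in Y^+$ only on the right side.*

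*Proof.* On the admissible functions of one side, $\mathcal L$ has the kernel and cokernel of a Cauchy–Riemann operator on a trivial bundle over a plane with a cylindrical end. By the index formula [Sch95], the two indices are $n\pm\mu_{CZ}$. They are nonnegative and have sum $2n$. Choose $Y^\pm$ of these dimensions.

Make both operators surjective by adding operators of finite rank. Then choose $\kappa^\pm$ to be isomorphisms from the kernels onto $Y^\pm$. By density, all these maps can be given by test functions supported in the respective open half-cylinders. Together with the formula in (3), they define an operator $\mathcal L_1$. It is injective by (3.1). It is a compact perturbation of $\mathcal L$, so it is invertible.

The invertible operators of the form $1+\text{compact}$ on a real Banach space form two components, distinguished by the Leray–Schauder sign [ET70]. Composing $\kappa^-+\kappa^+$ with a reflection preserving $Y^\pm$ reverses the sign of $\mathcal L_1\mathcal L^{-1}$, since $\int G\xi=0$. We may therefore join $\mathcal L$ to $\mathcal L_1$ by a polygonal path of invertible compact perturbations. Approximate the perturbations at the intermediate vertices by finite-rank operators given by test functions, and take $\ell$ large. ∎

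Use the same $\ell$ for all $\gamma$.

### 3.2. The moduli space

By the usual compactness argument for small energy, there is $\hbar\in(0,1)$ with this property: if a Floer solution on $[-1,1]\times S^1$ has contractible loops and energy at most $\hbar$, then its middle loop lies in the half-size charts of some $\gamma\in\mathcal P$. Put $h=2\max|H|+1$ and fix an integer
$$m>2r(r+1)h/\hbar .$$
We shall then choose $\varepsilon<\delta/4$ small, and finally $R$ large.

For $0\le\lambda\le1$ let $H^\lambda=\min(1,2\lambda)\rho_0(s)H_t$. Here $\rho_0$ has compact support, equals $1$ on $[0,(m+1)R]$, and is monotone on either side. Extend $J_t$ from this interval to a compatible family $J_z$, $z\in\mathbb P^1$.

The integers $j=1,\dots,m$ are called *places*. The place $j$ has core $\{|s-jR|\le1\}$ and *neck* $\{|s-jR|\le\ell\}$.

Our domains $\Sigma$ are nodal curves of genus zero with a holomorphic map $z:\Sigma\to\mathbb P^1$ of degree one and marked points $\zeta_-,\zeta_+$ over $0,\infty$. The component of degree one is the *main component*, and the others are *bubbles*. We consider maps $v:\Sigma\to M$ for which each bubble either has positive area, or has area zero and at least three special points.

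Let $d_\gamma(t,p)$ equal $|\varphi_{\gamma,t}^{-1}p|$ in the chart and $\delta$ outside it. Let $\rho_1$ be a cutoff equal to $1$ on $[-\ell,\ell]$ and supported in $(-\ell-1,\ell+1)$. For $c=(j,\gamma)$ put
$$n_c(v)=\max_\Sigma\ \rho_1(s-jR)\,d_\gamma(t,v).$$
Let $n^-_c$ and $n_c^+$ be the same maximum over $s\le jR-1$ and $s\ge jR+1$ respectively. With a cutoff $\rho_2$ equal to $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$, define
$$\Theta^\pm_c(\lambda,v)=5\max(0,2\lambda-1)\ \rho_2\big(n_c/2\varepsilon\big)\ \rho_2\big(n_c^\pm/\varepsilon\big).$$
If $n_c<2\varepsilon$, no bubble lies over the neck, and there $v=\varphi_{\gamma,t}(\xi_c)$. In particular $\Theta$ is continuous under uniform convergence. At each place it is nonzero for at most one $\gamma$.

Let $\mathbb R^\theta$ be the space of tuples $\theta=(\theta_c^\pm)$. Call $c$ a *$k$-cut* if $\theta_c^-,\theta_c^+\ge k$. Let $\chi^k:\mathbb R\to[0,1]$ be smooth, zero on $(-\infty,k+\frac12]$, and equal to $1$ exactly on $[k+1,\infty)$. Put $\chi^k_c=\chi^k(\theta_c^-)\chi^k(\theta_c^+)$.

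Let $\mathcal M$ be the space of pairs $(\lambda,v)$ such that $v$ is of class $W^{1,4}$, is $J_z$-holomorphic on the bubbles, and on the main component satisfies
$$\partial_sv+J\big(\partial_tv-X_{H^\lambda}(v)\big)=\sum_c C_{\chi^0_c}\,\xi_c,\qquad\text{where }\theta=\Theta(\lambda,v).\tag{3.3}$$
The term for $c=(j,\gamma)$ is translated to the neck $j$ and read in the chart of $\gamma$. Give $\mathcal M$ the Gromov topology, and put
$$Z=\{(\lambda,v)\in\mathcal M:\ \omega(v)\le rh\}.$$

**Proposition 3.2.** *For $\varepsilon$ small and then $R$ large, the following hold.*

1. *$\omega(v)\ge-h$ on $\mathcal M$, and $Z$ is compact.*
2. *Suppose two elements of $\mathcal M$ have the same $\lambda$ and a common 1-cut. Then the left part of one and the right part of the other join, by (3.1), to an element of $\mathcal M$. The two ways of doing this together preserve the total area.*
3. *Any $r$ elements of $Z$ with $\lambda=1$ have 5-cuts at a common place.*

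*Proof.* (1) Let $\alpha$ be the right side of (3.3). Choose $\varepsilon$ so that $\|\alpha\|_{L^2}^2\le2$ always; this does not involve $R$. We have
$$\omega(\partial_sv,\partial_tv-X_{H^\lambda})=\langle\partial_sv,\partial_sv-\alpha\rangle\ge\tfrac12|\partial_sv|^2-\tfrac12|\alpha|^2 .$$
Integration gives
$$E(v):=\int|\partial_sv|^2+\omega(\text{bubbles})\le2\big(\omega(v)+h\big).\tag{3.4}$$
Given a sequence in $Z$, pass to a subsequence along which each term of (3.3) is always present or always absent. Where a term is present, $\xi_c$ is bounded and $\mathcal L\xi_c$ is bounded in $L^4$. So a further subsequence converges inside that neck. Elsewhere the graphs are pseudoholomorphic of bounded energy, and Gromov compactness applies [MS12, Chapters 5 and 8]. The limit solves (3.3) because $\Theta$ is continuous.

(2) At a 1-cut we have $\chi_c^0=1$. By Lemma 3.1, the equation on the core says that (3.1) holds and that $\kappa^-\xi=0=\kappa^+\xi$. These are separate conditions on the two sides. The maximum principle gives $n_c=\max(n_c^-,n_c^+)<\varepsilon$, also for the joined map. Hence $\rho_2(n_c/2\varepsilon)=1$, and each $\Theta_c^\pm$ depends only on its own side. Areas add because the chart is contractible.

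(3) By (3.4) and the choice of $m$, on some segment $|s-jR|<R/2$ the total energy of the $r$ solutions is below $\hbar$. No bubble lies over this segment, since $\hbar<1$. By the choice of $\hbar$, each solution stays in the charts of a single $\gamma$ for $|s-jR|<R/2-1$. On a neck where a term of (3.3) is present, this holds by the definition of $\Theta$.

Each solution therefore satisfies $(\mathcal L-C_\sigma)\xi=0$ there for some $\sigma$, with $|\xi|\le\delta$. As $R\to\infty$, such functions subconverge to bounded solutions on the whole cylinder. These decay exponentially, so they vanish by Lemma 3.1(1). Thus $n_c\le\varepsilon/2$ when $R$ is large. ∎

## 4. Proof of the integral Arnold conjecture

### 4.1. Locality and the global chart

Regard the two ends of the cylinder as $k$-cuts for every $k$, at places $0$ and $m+1$, with $\chi^k=1$. Order cuts by their places. If $c<c'$ are cuts of $v$, its *$cc'$-block* is its restriction to the part of $\Sigma$ between their cores.

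Other objects will also split into blocks. At a cut, the coordinates $\theta^-$ of that place belong to the left and the coordinates $\theta^+$ to the right.

We say that a complex orbifold $X$ *factorizes* if, for each set of places, an open subset of $X$ is identified with a product $\prod X_{jj'}$ over consecutive places, compatibly with refinement. The components of a point are its blocks. A holomorphic bundle *factorizes* if on these subsets it is compatibly the direct sum of bundles on the factors.

A map or section is *$k$-local* if the following holds whenever $c<c'$ are $k$-cuts of a point: the $cc'$-block of the value depends only on $\lambda$ and on the $cc'$-block of the point, equivariantly for isomorphisms of blocks. Local endomorphisms and metrics are in addition required to be block diagonal.

All our local objects come from one formula. Put
$$w^k_{cc'}=\chi^k_c\,\chi^k_{c'}\prod_{c<c''<c'}(1-\chi^k_{c''}).$$

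**Lemma 4.1.** *Suppose that for all $c<c'$ a section, endomorphism or metric $o_{cc'}$ is given on the space of $cc'$-blocks.*

1. *Each $w^k_{cc'}o_{cc'}$ is $(k+1)$-local.*
2. *At each point, $\sum w^k_{cc'}o_{cc'}$ is a convex combination of the direct sums $\bigoplus o_{cc'}$ associated with sets of $k$-cuts.*
3. *$w^k_{cc'}>0$ if $c,c'$ are consecutive among all the $(k+1)$-cuts of the point.*

*Proof.* At a $(k+1)$-cut we have $\chi^k=1$, so the weights of blocks straddling it vanish. This gives (1), and (3) is immediate. For (2), give a set $I$ of cuts the weight $\prod_{c\in I}\chi^k_c\prod_{c\notin I}(1-\chi^k_c)$. ∎

Let $P=[0,1]\times\mathbb R^\theta\times M^2$, with points $(\lambda,\theta,p_-,p_+)$, and let
$$F=\mathbb R^\theta\oplus(\mathbb C^n)^m\oplus T_{p_-}M\oplus T_{p_+}M .$$
The point $p_-$ and its tangent space belong to the first block, and $p_+$ and its tangent space to the last. At a cut $(j,\gamma)$, the $j$-th copy of $\mathbb C^n$ is divided between the two sides as $Y^-\oplus Y^+$.

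**Theorem 4.2.** *There exist a factorizing complex orbifold $X$, a factorizing holomorphic bundle $W$, an embedding $Z\subset P\times X$ with first component $(\lambda,\Theta,v(\zeta_-),v(\zeta_+))$, and a compact neighbourhood $U$ of $Z$. Over $U$ there exist a continuous complex-linear idempotent $e$ of $W$ and a continuous section $\mathcal S$ of $\operatorname{im}e\oplus F$ with zero set $Z$. They have the following properties.*

1. *Each point of $U$ has at most one 1-cut at each place, and splits into blocks at its 1-cuts. The embedding, $e$ and $\mathcal S$ are 3-local.*
2. *The homology class $A$ of $v$ extends to a locally constant function on $U$. The virtual dimension is $1+2n+2c_1(A)$.*
3. *The constant maps at $\lambda=0$ are free. If submanifolds $M_\pm\subset M$ of complementary dimensions meet transversely at $x$, then the restriction of $\mathcal S$ to $\{\lambda=0,\ p_\pm\in M_\pm\}$ has local degree $\pm1$ at the constant map $x$.*

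This is proved in Section 5.

### 4.2. The perturbation

For each $c<c'$, the $cc'$-components of $e$ and $\mathcal S$ are continuous on the compact set of blocks of those points of $U$ for which $c,c'$ are 3-cuts. Approximate them by FOP sections on the space of blocks, and by smooth sections in the $F$-components. Sum the approximations with the weights $w^3_{cc'}$.

Let $e'$ be the spectral projection of the resulting endomorphism for the eigenvalues near $1$. Apply $e'$ to the $W$-component of the resulting section. By Lemmas 2.2 and 4.1, we obtain a 4-local FOP pair $(e',\mathcal S')$ on the interior of $U$, as close to $(e,\mathcal S)$ as we wish. Its zeros are then as close to $Z$ as we wish.

Cover each compact set of blocks by finitely many charts. Multiply the generators of Lemma 2.2(3) by bump functions and by $w^3_{cc'}$. The resulting sections are 4-local. They generate $W$, by Lemma 4.1(3) and the product statement in Lemma 2.2(3). Constant vectors and vector fields on $M$ are local and span $F$. So Proposition 2.3 applies within the class of 4-local sections.

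Choose a Morse–Smale pair which is Euclidean near its critical points. Its unstable and stable manifolds compactify to manifolds with corners, stratified by broken flow lines and mapping smoothly to $M$ [Weh12]. For critical points $x,x'$, pull back along
$$\overline W{}^u(x)\times\overline W{}^s(x')\to M^2 .$$
Replace $\mathcal S'$ by a small perturbation satisfying Proposition 2.3 for all pairs $(x,x')$.

### 4.3. The chain maps

For fixed $\lambda\in\{0,1\}$, the pullback has virtual dimension $|x|-|x'|+2c_1(A)$, where $|x|$ is the Morse index. Let $\Phi^\lambda_a(x,x')$ be the signed number of free zeros of area $a$ in virtual dimension zero. The signs come from the complex orientations and from fixed orientations of the real factors. Since $c_1(A)\in N\mathbb Z$, the matrix $\Phi_a^\lambda$ preserves the grading modulo $2N$.

By Proposition 2.3, the free zero sets of dimension at most one are compact, also when $\lambda$ varies. Their boundary points occur only at $\lambda=0,1$ or where a rigid Morse flow line breaks off. Counting them shows, with the usual sign depending on the parity of $|x|$, that $\Phi^0_a$ and $\Phi_a^1$ are chain homotopic chain maps. Put $\Phi_a=\Phi^1_a$.

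At $\lambda=0$, the elements of $Z$ are holomorphic. None has negative area, so $\Phi_a^0=0$ for $a<0$. Those of area zero are constant. If $|x|=|x'|$, the closures of $W^u(x)$ and $W^s(x')$ meet only when $x=x'$, and then only at $x$. By Theorem 4.2(3), $\Phi_0^0$ is diagonal with entries $\pm1$. This proves Theorem B(1).

### 4.4. The involution

Fix distinct critical points $x_1,\dots,x_r$ and distinct critical points $x_1',\dots,x_r'$. The corresponding minor of $\Phi$ is
$$\sum\operatorname{sgn}(\pi)\prod_{i=1}^r\operatorname{sgn}(u_i)\,T^{\omega(u_i)} .$$
The sum runs over permutations $\pi$ and tuples in which $u_i$ is a zero counted in $\Phi(x_i,x'_{\pi(i)})$. Consider the tuples of total area at most zero.

Each $u_i$ is close to an element $v_i\in Z$ with $\lambda=1$. By Proposition 3.2(3), there is a place at which every $u_i$ has a 4-cut. Let $j$ be the first such place. Since $r>\#\mathcal P$, two of these cuts involve the same orbit. Take the lexicographically first such pair $i<i'$, and exchange the parts of $u_i$ and $u_{i'}$ to the right of $j$.

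The new points lie in the interior of $U$. To see this, perform the same exchange on $v_i$ and $v_{i'}$. By Proposition 3.2, the new tuple lies in $\mathcal M$, has total area at most zero, and has all areas at least $-h$. So all its members lie in $Z$. The embedding of $Z$ is 3-local, and exchanging is uniformly continuous on compact sets. The claim follows if $\mathcal S'$ was chosen close enough to $\mathcal S$.

Near all four points, locality gives
$$\mathcal S'(u^{\rm left},u^{\rm right})=\big(\mathcal S'_{\rm left}(u^{\rm left}),\ \mathcal S'_{\rm right}(u^{\rm right})\big).$$
The new points are therefore zeros. They are free, because isotropy groups are products over blocks. The derivatives at $u_i$ and $u_{i'}$ are block diagonal and invertible, so all four blocks are invertible. Hence the new zeros are nondegenerate and of virtual dimension zero.

The sign of each of the four zeros is the product of a left sign, a right sign, and a reordering sign which depends only on the cut $(j,\gamma)$. The exchange thus preserves $\prod\operatorname{sgn}(u_i)$ and the total area, while it reverses $\operatorname{sgn}\pi$. It also preserves $j$ and the pair $(i,i')$, so it is an involution. All terms of total area at most zero cancel. This proves Theorem B(2). ∎

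### 4.5. Proof of Theorem A

A small perturbation of $\omega$ changes neither $c_1$ nor, by nondegeneracy, $\#\mathcal P$. So we may take $[\omega]$ rational. Multiplying $\omega$ and $H$ by the same integer makes it integral.

By the Smith normal form, $CM$ is the direct sum of an acyclic complex and a complex $C'$ with
$$C'_i=B_i\oplus F_i\oplus U_i .$$
Here the differential vanishes on $B_i\oplus F_i$ and maps $U_{i+1}$ to $B_i$ by the diagonal matrix of the $\tau_i$ invariant factors. The rank $r$ of $C'$ is the bound in Theorem A.

Suppose that $r>\#\mathcal P$. Let $\Phi'$ be the map of Theorem B composed with the inclusion of $C'$ and the projection to $C'$. It preserves the flag $B\subset B\oplus F\subset C'$. The differential conjugates its action on the top quotient to its action on $B$. Hence
$$\det\Phi'=\det\big(\Phi'|_{(B\oplus F)/B}\big)\prod_i\det(\Phi'|_{B_i})^2 .$$
If $B_i\neq0$, let $p$ be a prime dividing its smallest invariant factor. Then $B_i/pB_i$ is the torsion of the homology in degree $i$, tensored with $\mathbb F_p$. By Theorem B(1), the reduction of $\det(\Phi'|_{B_i})$ modulo $p$ is a polynomial in $T$ with nonzero constant term. The first factor has the same property for any prime.

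Every factor therefore has a nonzero coefficient of $T^0$, so its lowest exponent is at most zero. Lowest exponents add, and so $\det\Phi'\notin T\mathbb Z[T]$. By the Cauchy–Binet formula, this contradicts Theorem B(2). ∎

## 5. The global Kuranishi chart

We now prove Theorem 4.2. All constructions take place near $Z$, and we shrink the neighbourhood finitely many times.

### 5.1. Rational maps

Let $B$ be the moduli space of genus zero stable maps
$$(z,f):(\Sigma,\zeta_-,\zeta_+)\to\mathbb P^1\times\mathbb P^K$$
with $\deg z=1$, $z(\zeta_-)=0$ and $z(\zeta_+)=\infty$. Genus zero stable maps to a homogeneous projective variety form a complex orbifold in which smooth domains are dense [FP97]. The conditions on $\zeta_\pm$ are transverse, by the action of $PGL_2$. So $B$ is a complex orbifold. The spaces $V=H^0(\Sigma,f^*T\mathbb P^K)$ of deformations of $f$ form a holomorphic bundle whose rank is $\dim B$.

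View $f$ as a meromorphic map to $\mathbb C^K$. Every bubble tree contains a pole. Suppose that no pole lies over the cores at a given set of places. Partial fractions then write $f=\sum f_{jj'}$ on the main component. Here $f_{jj'}$ has its poles between the consecutive cores $j,j'$, and all summands but the last vanish at $\infty$.

Near the poles of one summand the others are holomorphic, and translations of $\mathbb C^K$ extend to $\mathbb P^K$. So each summand extends over the bubbles between its two cores. This construction is holomorphic in families and is inverted by addition. Thus $B$ and $V$ factorize.

**Lemma 5.1.** *Suppose that a block $f$ is nonconstant on every component of its domain, and let $\Gamma$ be its automorphism group. Let $E$ be a finite-dimensional $\Gamma$-invariant space of vector-valued differential forms, supported away from the nodes. Then $E$ and $E^*$ are summands of a sum of copies of the corresponding block of $V$.*

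*Proof.* Evaluation embeds $E$ in a sum of permutation representations $\mathbb C[O]$ on generic orbits. These are self-dual. Since $f$ is constant on $O$, a component $S$ contains at most $\deg f|_S$ points of $O$. So $f^*\mathcal O(1)(-O-\zeta_+)$ has degree at least $-1$ on one component and at least $0$ on the others, and its $H^1$ vanishes. By the Euler sequence, the sections of $f^*T\mathbb P^K$ vanishing at $\zeta_+$ map onto $\mathbb C[O]^K$. ∎

Fix a capping disc for each $\gamma$. Each block of $v$ then has an integer area $\omega_{cc'}$, and these areas are additive. Write $n_S$ for the number of special points on a component $S$.

**Lemma 5.2.** *For suitable $K,k_0,k_1$ there is a continuous 1-local map $Z\to B$, $v\mapsto f_v$, such that $f_v$ has the domain of $v$ and is invariant under $\operatorname{Aut}(v)$. Its degrees on a bubble $S$ and on a block are*
$$d_S=k_0\big(2\omega(v|_S)+n_S-2\big),\qquad d_{cc'}=k_0\big(\omega_{cc'}+k_1(j'-j)\big).$$
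*Each block of $f_v$ is nonconstant on every component.*

*Proof.* By compactness, we can choose $k_0$ divisible by the orders of all the groups $\operatorname{Aut}(v)$. The numbers $d_S$ are positive by stability, and they add when a node between two bubbles is smoothed.

*Line bundles.* Consider the compact space of $cc'$-blocks of those $v\in Z$ for which $c,c'$ are $\frac12$-cuts. Complete each block to a closed curve by adding the rest of $\mathbb P^1$. Let its bubble trees be attached at points $z_i$, and let $m_i$ be the sum of the $d_S$ over the $i$-th tree. Put $d=d_{cc'}$.

Let $L_{cc'}$ be the line bundle which equals $\mathcal O(d)(-\sum m_iz_i)$ on the main component and has degree $d_S$ on each bubble. This determines it up to unique isomorphism. In a versal family it is $z^*\mathcal O(d)$ twisted by the divisors of subtrees. Its pullback to the whole domain satisfies $L_{cc'}\otimes L_{c'c''}=L_{cc''}$.

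Continuous families of invariant sections can be constructed locally and patched. Near a given block, stabilize the domains by the preimage of a transverse submanifold of codimension two in $\mathbb P^1\times M$. They become fibres of one holomorphic family, uniquely up to the automorphism group $\Gamma$ of the block. For large $k_1$ we have $H^1(L_{cc'}(-\zeta_+))=0$. So sections extend over the family, with any prescribed vanishing at $\zeta_+$, and can be averaged over $\Gamma$.

*Numerators.* Choose finitely many continuous families of invariant sections $g_{cc',i}$ with no common zero on the block or on its two cores. Require them to vanish at $\infty$ unless $c'$ is the right end. Locally they exist because $L_{cc'}$ is the $k_0$-th power of an equivariant bundle of positive degree on every component. For a generic section $\sigma$ of that bundle, vanishing at $\infty$ if required, the section $(\prod_{g\in\Gamma}g\sigma)^{k_0/|\Gamma|}$ is invariant and nonzero at a prescribed point.

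*Denominators.* Choose a continuous family of invariant sections $q_{cc'}$ whose restriction to the main component, a polynomial $q$, satisfies two conditions:

- $q\ne0$ and $|\arg q|<\frac{\pi}{4(m+1)}$ on and to the left of the core of $c$;
- the same holds for $q/z^d$ on and to the right of the core of $c'$.

The condition at an end is omitted. These conditions are open and convex, so it suffices to meet them at a single block. Take
$$q=\big(1-(z/z_*)^{\,d-l\sum m_i}\big)\prod_i\big(1-(z/z_i)^l\big)^{m_i}.$$
Here $z_*$ lies between the two necks, and its argument makes the leading coefficient positive. If $c$ is the left end, use the corresponding monic factors. If $c'$ is the right end, $z_i=\infty$ is allowed. If both are ends, take $q=0$.

The $z_i$ lie outside the two necks, so the conditions hold when $l$, and then $k_1$, are large. The polynomial $q$ vanishes to order at least $m_i$ at $z_i$. It therefore extends over the bubbles, and we average the extension.

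*Assembly.* Define
$$\bar q_{cc'}=\sum_I\ \prod_{c''\in I}\chi^0_{c''}\prod_{c''\notin I}(1-\chi^0_{c''})\ \prod q_{\rm block}.$$
Here $c''$ ranges over the pairs strictly between $c$ and $c'$, $I$ ranges over sets of such pairs, and the last product is over the blocks into which $I$ divides $(c,c')$. Put $\bar q_{cc}=1$. By the conditions on arguments, $\bar q_{cc'}$ has no zero on or beyond the cores of $c$ and $c'$. At an intermediate 1-cut $c''$ we have $\bar q_{cc'}=\bar q_{cc''}\bar q_{c''c'}$.

Writing $-$ and $+$ for the two ends, set
$$f_v=\Big[\ \bar q_{-+}\ :\ \big(w^0_{cc'}\ \bar q_{-c}\ g_{cc',i}\ \bar q_{c'+}\big)_{c,c',i}\ \Big].$$
There is no base point: between consecutive 1-cuts $c,c'$, cores included, some coordinate indexed by $(c,c',i)$ is nonzero. There is no pole on the core of a 1-cut.

In the ratio of a coordinate to $\bar q_{-+}$, all factors beyond the nearest enclosing 1-cuts cancel. This ratio therefore depends only on the enclosing block and has its poles there. It vanishes at $\infty$ unless that block is the last. This proves locality. The degrees are as stated, and they are positive on the main components for large $k_1$. ∎

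### 5.2. The thickening

Fix a smooth family of complex-linear surjections $\pi_{z,p}:\mathbb C^k\to(T_pM,J_z)$. A *source* for $c<c'$ is a continuous family of linear maps from $V_{cc'}$ to $\mathbb C^k$-valued $(0,1)$-forms on the curves of $B_{cc'}$. Its support in the universal curve must be compact, avoid the nodes, and lie strictly between the two cores.

Given finitely many sources $\Lambda_i$, each with its own pair $(c,c')$, and a tuple $\eta=(\eta_i)$ of vectors of $V$, put
$$\Lambda\eta=\sum_i w^1_{cc'}\,\Lambda_i\big((\eta_i)_{cc'}\big).$$

Let $\mathcal B=[0,1]\times\mathbb R^\theta\times B$. The *thickening* $\mathcal T\to\mathcal B$ consists of the triples $(v,\eta,y)$ over $(\lambda,\theta,b)$, with $v:\Sigma_b\to M$ and $y\in(\mathbb C^n)^m$, which solve the equation defining $\mathcal M$ with two changes. The parameter $\theta$ is now free, and the term
$$\pi(\Lambda\eta)+\sum_{c=(j,\gamma)}\chi^0_c\,\beta'y_j$$
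is added to the right side. Give $\mathcal T$ the topology of uniform convergence in the universal curve.

Lemma 5.2 embeds $Z$ in $\mathcal T$, with $\theta=\Theta$ and $\eta=y=0$. Near $Z$, the map $v$ sends the neck of each $\frac14$-cut into the corresponding chart, so the equation makes sense.

Let $D^1$ be the linearization in $(v,\eta,y)$ at a solution. It is Fredholm from $W^{1,4}$ to $L^4$, of index $2n+2c_1(A)+\dim_{\mathbb R}(\eta,y)$. Let $D^0$ be its complex-linear part, and put $D^\sigma=(1-\sigma)D^0+\sigma D^1$.

No source reaches the core of a 2-cut. By Lemma 3.1 and (3.1), the equation there says exactly that
$$\xi=\beta\xi^-+(1-\beta)\xi^+,\qquad y_j=\kappa^-\xi+\kappa^+\xi .\tag{5.1}$$
A point of $\mathcal T$ is therefore the same as a collection of independent solutions on the blocks between its 2-cuts, with admissible boundary values. In particular $y$ is 2-local for the splitting $Y^-\oplus Y^+$. So is $\Theta$, as in Proposition 3.2(2).

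Since $G$ is complex linear, $D^\sigma$ has the form $G\xi+\beta'(\kappa_\sigma\xi-y_j)$ on such a core. Hence $\ker D^\sigma$ splits in the same way, and each summand depends only on its own block.

### 5.3. Gluing

In a chart of $B$, write the curves near each node as $x_1x_2=\epsilon$. Give them the metric induced by $|dx_1|^2+|dx_2|^2$, extended smoothly elsewhere.

**Lemma 5.3.** *Locally uniformly on $B$, functions bounded in $W^{1,4}$ are bounded and equicontinuous, and*
$$\|\xi\|_{1,4}\le\mathrm{const}\,\big(\|\bar\partial\xi\|_4+\|\xi\|_\infty\big).$$

*Proof.* Only the regions $\{x_1x_2=\epsilon,\ |x_i|\le1\}$ need attention. On the half where $|x_i|\ge|\epsilon|^{1/2}$, the metric lies between $|dx_i|^2$ and $2|dx_i|^2$. Morrey's inequality holds on these annuli with a constant independent of the small inner radius. This gives the first claim.

Let $g_i$ be the Cauchy transform, in the $x_i$-plane, of the restriction of $\bar\partial\xi$ to the $i$-th half. Then $\|g_i\|_\infty$ and the Euclidean norm $\|dg_i\|_4$ are bounded by a constant times $\|\bar\partial\xi\|_4$. Enlarging a conformal metric decreases the $L^4$ norm of a 1-form, so this bound holds on the whole region.

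The function $\xi-g_1-g_2$ is bounded and holomorphic. It is thus the sum of power series in $x_1$ and in $x_2$ with bounded coefficients. Its derivative is bounded where $|x_1|,|x_2|\le\frac12$. ∎

**Proposition 5.4.** *For any choice of sources, the following hold.*

1. *Surjectivity of $D^\sigma$ is an open condition on $\mathcal T\times[0,1]$. Where it holds, $\ker D^\sigma$ varies continuously in the uniform norm.*
2. *Near a point where $D^1$ is onto, $\mathcal T$ is the product of a chart of $\mathcal B$ and a ball. The parametrization is smooth along the ball, with tangent space $\ker D^1$ and with uniformly bounded derivatives of each order.*

*Proof.* Extend the given map $v_0$ to maps $u_b$ on the curves over nearby $b\in\mathcal B$. Near a node use $v_0(x_1,0)+v_0(0,x_2)-v_0(0,0)$ in a chart of $M$. Elsewhere use a trivialization of the family, and interpolate.

In exponential coordinates at $u_b$, the equation becomes $\mathcal F_b(\Xi)=0$, where $\Xi$ includes the variations of $\eta$ and $y$. We have $\|\mathcal F_b(0)\|_4\to0$ as $b$ tends to the given base point. The map $\mathcal F_b$ is affine in the first derivatives of $\Xi$, with coefficients smooth in $\Xi$, and $\|du_b\|_4$ is bounded. By Lemma 5.3, all its derivatives are uniformly bounded on a small $W^{1,4}$ ball. Moreover,
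$$\|\Xi\|_{1,4}\le\mathrm{const}\,\big(\|d\mathcal F_b(0)\Xi\|_4+\|\Xi\|_\infty\big),$$
$$\|\mathcal F_b(\Xi)-\mathcal F_b(0)-d\mathcal F_b(0)\Xi\|_4\le\mathrm{const}\,\|\Xi\|_\infty\|\Xi\|_{1,4},$$
the second for small $\|\Xi\|_\infty$. Together these show that uniformly small solutions are small in $W^{1,4}$. The first estimate therefore also holds uniformly for the operators $D^\sigma$ at nearby solutions.

Let $D_i$ be a sequence of operators of either kind, with parameters tending to those of an operator $D$ at the given solution. The first estimate and equicontinuity give:

(∗) If $\|\Xi_i\|_\infty=1$ and $D_i\Xi_i\to0$, then a subsequence converges uniformly to a nonzero element of $\ker D$.

So the dimension of the kernel is upper semicontinuous. The index is constant, and (1) follows.

For (2), choose finitely many point evaluations and coordinates, written $\operatorname{ev}$, which restrict to an isomorphism on $\ker D^1$. By (∗), the operators $(d\mathcal F_b(0),\operatorname{ev})$ are uniformly bounded below. They have index zero, so they are uniformly invertible. The inverse function theorem gives a unique small solution for each small value of $\operatorname{ev}$, with the stated bounds. It depends continuously on $b$, by equicontinuity and uniqueness. All nearby points of $\mathcal T$ arise in this way, since they are small in $W^{1,4}$. ∎

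We now choose the sources. Fix a point of $Z\times[0,1]$. By (3.2), the cokernel of $D^\sigma$ is represented by forms vanishing on the cores of the 2-cuts. By density, we may take them to be smooth, each supported in one block between consecutive 2-cuts and away from the nodes.

By Lemma 5.1, these forms are values of equivariant linear maps on copies of $V_{cc'}$, followed by $\pi$. Extend the maps to nearby curves, average, and cut off. This gives sources, and their weights are positive by Lemma 4.1(3). By openness and compactness, finitely many sources make every $D^\sigma$ surjective near $Z$.

### 5.4. A tubular neighbourhood

After enlarging $k$, choose an embedding $\iota:M\to\mathbb C^k$ and a family of complex-linear injections $\iota_0:(T_pM,J_z)\to\mathbb C^k$, with values in complementary coordinate subspaces. Then $\iota_\sigma=(1-\sigma)\iota_0+\sigma\,d\iota$ is injective for all $\sigma$.

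A *probe* is defined like a source, but is a 2-form with values in $\operatorname{Hom}(\mathbb C^k,V_{cc'})$. Finitely many probes, weighted by $w^1_{cc'}$, give by integration a complex-linear map $\psi$ from $\mathbb C^k$-valued functions to a sum of copies of $V$. Put
$$\Psi(v,\eta,y)=\big(\psi(\iota\circ v),\ \eta,\ \bar y\big),\qquad\bar y_j=y_j\prod_\gamma\big(1-\chi^1_{(j,\gamma)}\big).$$
This takes values in a bundle $W'\to B$ which is a sum of copies of $V$ and of $(\mathbb C^n)^m$. Assign the $j$-th copy of $\mathbb C^n$ in $W'$ to the left of the place $j$. Let $X$ be the total space of $W'$. It factorizes, and $\Psi$ is 2-local. Define linear maps on $\ker D^\sigma$ by
$$\Psi^\sigma(\xi,\eta,y)=\big(\psi(\iota_\sigma\xi),\ \eta,\ \bar y\big).$$
Thus $\Psi^1$ is the fibrewise derivative of $\Psi$.

By (5.1), a solution is determined by $\eta$, $\bar y$ and its values off the cores of the 2-cuts. The same holds for an element of $\ker D^\sigma$. Lemma 5.1 and compactness therefore give finitely many probes for which every $\Psi^\sigma$ is injective along $Z$. Then $\Psi$ separates nearby points in a fibre of $Z\to\mathcal B$. The remaining pairs of points in a common fibre form a compact set, and finitely many further probes separate them. Fibres are taken in orbifold charts here, so $\Psi|_Z$ also preserves isotropy groups.

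Lemma 4.1 provides a smooth 2-local Hermitian metric on $W'$. Let $N^\sigma\to\mathcal T$ be the real orthogonal complement of $\Psi^\sigma(\ker D^\sigma)$. These form a continuous family of 2-local subbundles. The bundle $N^1$ is the fibrewise normal bundle, and $N^0$ is complex. Composing orthogonal projections along a fine subdivision of $[0,1]$ gives a 2-local isomorphism $N^1\cong N^0$.

Consider the map
$$N^1\to[0,1]\times\mathbb R^\theta\times X,\qquad(\mathbf v,\nu)\mapsto\Psi(\mathbf v)+\nu .$$
By Proposition 5.4(2) and Arzelà–Ascoli, its fibrewise derivative is continuous. This derivative is invertible along the zero section. So the map is a local homeomorphism there, and it is injective on $Z$. It therefore takes a neighbourhood of $Z$ homeomorphically onto an open set.

Its inverse is 2-local near $Z$. Indeed, suppose that $\Psi(\mathbf v)+\nu$ and $\Psi(\mathbf v')+\nu'$ have the same $\lambda$ and the same $cc'$-block. Replace the $cc'$-block of $(\mathbf v,\nu)$ by that of $(\mathbf v',\nu')$, using (5.1). The area does not change, because the degree $d_{cc'}$ records the area of the block. By Proposition 3.2(2) and compactness, the result is again near $Z$. It has the same image as $(\mathbf v,\nu)$, so it equals $(\mathbf v,\nu)$.

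We may thus regard $v,\eta,y$ and $\nu\in N^0$ as continuous 2-local functions on a compact neighbourhood $U$ of $Z$ in $P\times X$.

### 5.5. The section

It remains to impose the equation $f=f_v$. Let $U_0\subset U$ be the closed set where $\nu=\eta=y=0$ and $\theta=\Theta$. On $U_0$ we have $(\lambda,v)\in Z$. The maps $f$ and $f_v$ are then close and have the same degree on every component.

Both maps are points of the projectivization of $H^0(\Sigma,f^*\mathcal O(1))^{K+1}$, whose tangent space at $f$ is $V$. A smooth Hermitian metric gives an affine chart centred at $f$, with values in $V$ and with derivative the identity. The same construction applies to each block, with the normalization at $\infty$ imposed where required.

Let $\Delta_{cc'}\in V_{cc'}$ be the coordinate of the block of $f_v$ in the chart centred at the block of $f$. On the points of $U_0$ with 2-cuts $c,c'$, it depends continuously on $\lambda$ and the $cc'$-block alone. Extend it to the space of blocks by Tietze's theorem and averaging, and put
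$$\Delta=\sum w^2_{cc'}\Delta_{cc'}.$$
This is a 3-local section of $V$. On $U_0$ it is the value at $f_v$ of a convex combination of charts centred at $f$, all with derivative the identity. So, if $U$ is small, it vanishes on $U_0$ exactly where $f=f_v$.

*Proof of Theorem 4.2.* Let $W$ be the sum of $W'$, the bundle of the vectors $\eta$, and $V$. Let $e$ be the orthogonal projection onto $N^0$ on the first summand and the identity on the others. Put
$$\mathcal S=\Big(\nu,\ \eta,\ \Delta\ ;\ \theta-\Theta(\lambda,v),\ y,\ \exp_{p_-}^{-1}v(\zeta_-),\ \exp_{p_+}^{-1}v(\zeta_+)\Big).$$
Its zero set is $Z$, and (1) has been verified above. Statement (2) follows from $\operatorname{rank}V=\dim B$ and $\operatorname{rank}_{\mathbb R}N^0=\operatorname{rank}_{\mathbb R}W'-\operatorname{ind}D^1$.

For (3), consider a constant map $x$ at $\lambda=0$. Its domain is smooth, so it is free. Nearby on this slice there are no cuts, and $\Theta=0$. The linearization in $v$ alone is onto, and its kernel consists of the constants. Hence $(\nu,\eta,y,\theta,f,o,p_\pm)$, with $o=v(\zeta_-)$, are continuous local coordinates on the slice. Where $\eta=y=0$, the map $v$ is the constant $o$.

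Scale $(\nu,\eta,y,\theta)$ to zero in the arguments of the other three components of $\mathcal S$. This homotopy does not change the zero set. It ends at
$$\big(\nu,\ \eta,\ \Delta(f,f_o)\ ;\ \theta,\ y,\ \exp_{p_-}^{-1}o,\ \exp_{p_+}^{-1}o\big).$$
For $p_\pm\in M_\pm$, the last two entries locally determine $(o,p_-,p_+)$, by transversality. Then $\Delta(f,f_o)$ locally determines $f$. So this is a locally injective map between manifolds of the same dimension, and its local degree is $\pm1$. ∎

## References

- [AB21] M. Abouzaid, A. Blumberg, *Arnold conjecture and Morava K-theory*, arXiv:2103.01507.
- [AB24] M. Abouzaid, S. Bai, *Bordism and resolution of singularities*, arXiv:2412.04451.
- [AMS21] M. Abouzaid, M. McLean, I. Smith, *Complex cobordism, Hamiltonian loops and global Kuranishi charts*, arXiv:2110.14320.
- [BX22a] S. Bai, G. Xu, *An integral Euler cycle in normally complex orbifolds and $\mathbb Z$-valued Gromov–Witten type invariants*, arXiv:2201.02688.
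- [BX22b] S. Bai, G. Xu, *Arnold conjecture over integers*, arXiv:2209.08599.
- [BX26] S. Bai, G. Xu, *Integral Hamiltonian Floer theory: foundations*, arXiv:2606.15847.
- [ET70] K. D. Elworthy, A. Tromba, *Differential structures and Fredholm maps on Banach manifolds*, Proc. Sympos. Pure Math. 15 (1970).
- [FO01] K. Fukaya, K. Ono, *Floer homology and Gromov–Witten invariant over integer of general symplectic manifolds: summary*, Adv. Stud. Pure Math. 31 (2001).
- [FP97] W. Fulton, R. Pandharipande, *Notes on stable maps and quantum cohomology*, Proc. Sympos. Pure Math. 62 (1997).
- [FW22] B. Filippenko, K. Wehrheim, *A polyfold proof of the Arnold conjecture*, Selecta Math. 28 (2022).
- [GV85] I. Gessel, G. Viennot, *Binomial determinants, paths, and hook length formulae*, Adv. Math. 58 (1985).
- [Lin73] B. Lindström, *On the vector representations of induced matroids*, Bull. London Math. Soc. 5 (1973).
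- [MS12] D. McDuff, D. Salamon, *J-holomorphic curves and symplectic topology*, 2nd ed., AMS, 2012.
- [OAI26] OpenAI, *Sharpness of the cyclic integral Floer bound below the stable Morse number*, preprint, github.com/openai/math, 2026.
- [Par13] B. Parker, *Integral counts of pseudo-holomorphic curves*, arXiv:1309.0585.
- [PSS96] S. Piunikhin, D. Salamon, M. Schwarz, *Symplectic Floer–Donaldson theory and quantum cohomology*, in Contact and Symplectic Geometry, Cambridge, 1996.
- [Rez22] S. Rezchikov, *Integral Arnol'd conjecture*, arXiv:2209.11165.
- [Sal99] D. Salamon, *Lectures on Floer homology*, IAS/Park City Math. Ser. 7 (1999).
- [Sch95] M. Schwarz, *Cohomology operations from $S^1$-cobordisms in Floer homology*, thesis, ETH Zürich, 1995.
- [Weh12] K. Wehrheim, *Smooth structures on Morse trajectory spaces, featuring finite ends and associative gluing*, Geom. Topol. Monogr. 18 (2012).
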